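# Elliptic root arrangements are aspherical

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the complement of the elliptic arrangement of every reduced irreducible root system is a K(π,1). Consequently the discriminant complements of the simply elliptic singularities $\tilde E_6,\tilde E_7,\tilde E_8$ are aspherical, and the corresponding double affine Artin groups have finite classifying spaces. The proof lifts the Ion–Sahi symmetry of the three affine nodes to a space of stability conditions. This gives two height functions, and using them alternately contracts the space.

## 1. Introduction

Let $R$ be a reduced irreducible root system of rank $n$. Short roots have square length 2, and in types $ADE$ all roots are short. Put $d_\alpha=(\alpha,\alpha)/2$ and $\Lambda=\mathbb ZR\oplus\mathbb Z\delta_1\oplus\mathbb Z\delta_2$, where $\delta_1,\delta_2$ span the radical of the form. As in [IS, §4.1], let
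$$\tilde R=\{\alpha+d_\alpha(a\delta_1+b\delta_2):\alpha\in R,\ a,b\in\mathbb Z\}.$$
Define
$$\mathcal Z=\{Z\in\operatorname{Hom}(\Lambda,\mathbb C): Z(\delta_1)=-1,\ Z(\delta_2)=i,\ Z(\alpha)\ne0\text{ for all }\alpha\in\tilde R\}.$$
This is the complement in $\mathbb C^n$ of the hyperplanes $(z,\alpha^\vee)\in\mathbb Z+\mathbb Zi$. Any other lattice in $\mathbb C$ gives a homeomorphic space.

**Theorem A.** *The space $\mathcal Z$ is aspherical.*

**Corollary B.**

1. *The regular orbit space of the double affine Weyl group of $\tilde R$ is a classifying space for the double affine Artin group. This group is torsion-free, has a finite classifying space, and has cohomological dimension $n+1$.*
2. *The complement of the discriminant in the semi-universal deformation of a simply elliptic hypersurface singularity is aspherical.*

### Previous results

The finite analogue of Theorem A is due to Deligne [De], and the affine analogue to Paolini and Salvetti [PS]. In the elliptic case, the classical fibrations of configuration spaces of surfaces handle $R=A_n$ and $R=B_n$. I know of no unconditional result for $D_n$, $E_6$, $E_7$, $E_8$ or $F_4$.

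Expectations were divided. Allcock [Al] proved asphericity, including Corollary B(2), conditionally on his conjecture that the universal branched covers of finite Coxeter arrangements are CAT(0). Saito [Sa] was led by the non-cancellativity of elliptic Artin monoids to expect nontrivial higher homotopy groups. Theorem A removes Allcock's hypothesis in the simply elliptic case and answers Saito's question negatively for the systems $\tilde R$.

We prove that a covering $\mathrm{Stab}^\circ\to\mathcal Z$, consisting of stability conditions near a Kodaira fibre, is contractible. Coverings of this kind were constructed by Rota [Ro] and Karube [Ka], who conjectured simple connectivity in their settings. We do not treat elliptic root systems in which $\delta_1$ and $\delta_2$ play unequal roles.

### Method and credits

The key idea of Ion and Sahi [IS] is that the affine node comes in three equivalent copies,
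$$\delta_1-\theta,\qquad \delta_1+\delta_2-\theta,\qquad \delta_2-\theta,$$
where $\theta$ is the highest short root. A braid group moves them into one another and fixes the finite nodes. So an argument made with one affine structure can be repeated with another.

One affine structure gives a height function on $\mathrm{Stab}^\circ$. It lets us push the lowest phase of a fixed object towards the next integer, but not across it. A lift of the Ion–Sahi generator $\mathfrak a$ (Lemma 3.2) gives a second height function, whose barriers are at $\frac14+\mathbb Z$. Each function crosses the barriers of the other.

Several other ideas are borrowed:

- measuring complexity by multiplicities of cohomology sheaves (Ishii–Uehara [IU]);
- contracting a stability space by moving phases (Bayer–Bridgeland [BaB]);
- relating normal forms to cohomological amplitude (Brav–Thomas [BT]);
- polytopes of subobjects (Baumann–Kamnitzer–Tingley [BKT]);
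- combinatorial Morse theory (Bestvina–Brady [BeB]).

I also recall an announcement, attributed to OpenAI, of a proof of the K(π,1) conjecture for ordinary Artin groups using "harmonic heights" built from layers of twisted complexes. I have not been able to consult it. It suggested using one cohomology layer as a height, but no result of it is used here.

## 2. The category

Let $k=\mathbb C((u))$. Finite-dimensional division algebras over $k$ are fields, and conics over finite extensions of $k$ have points.

Choose a relatively minimal elliptic surface $\pi:\Sigma\to\Delta$ with a section, over an affine neighbourhood of $0\in\mathbb A^1_k$, with $\omega_\Sigma$ trivial. In types $ADE$, take the fibre $C$ over $0$ to be the split Kodaira fibre of type $R$. (Here $k=\mathbb C$ works equally well.) In the other types use the following equations, whose fibres are given by Tate's algorithm.

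| $R$ | equation | geometric fibre |
|---|---|---|
| $B_n$, $n\ge2$ | $w^2=z^3+uz^2+t^{2n}$ | $\tilde A_{2n-1}$ |
| $C_n$, $n\ge3$ | $w^2=z^3+tz^2+ut^n$ | $\tilde D_{n+1}$ |
| $F_4$ | $w^2=z^3+ut^4$ | $\tilde E_6$ |
| $G_2$ | $w^2=z^3+ut^3$ | $\tilde D_4$ |

Galois acts by the usual diagram automorphism, and $R$ consists of the orbit sums of the simply laced roots. Write $C=\sum_{i=0}^n n_iC_i$, with $C_0$ meeting the section. Each $C_i$ is a projective line over a finite extension of $k$.

Let $\mathcal D\subset D^b(\Sigma)$ consist of the complexes supported on $C$. Its standard heart is denoted $\mathrm{Coh}$. By Serre duality, $\mathcal D$ is 2-Calabi–Yau.

The invariants $(c_1,\chi)$ assign to each object a class in $\Lambda$, and the Euler form is $(\ ,\ )$. A rational point has class $\delta_1$, and $\mathcal O_C$ has class $\delta_2$. With $\alpha_1,\dots,\alpha_n$ the simple roots and $\alpha_0=\delta_2-\theta$,
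$$[\mathcal O_{C_i}(m-1)]=\alpha_i+m\,d_{\alpha_i}\delta_1 .$$
We evaluate linear forms on objects through their classes.

For $S=\mathcal O_{C_i}(m)$ put
$$\mathrm{tw}_S(A)=\operatorname{Cone}\bigl(R\operatorname{Hom}(S,A)\otimes_{\operatorname{End}S}S\to A\bigr).$$
Over $\bar k$ this is a product of commuting spherical twists [ST], so it is an equivalence. It acts on $\Lambda$ by the reflection in $[S]$. Let $G$ be the group generated by these twists.

A *curve object* is a shift of a $G$-translate of some $\mathcal O_{C_i}(m)$. A curve object $S$ has primitive class, satisfies $\operatorname{Ext}^1(S,S)=0$, and has a twist $\mathrm{tw}_S\in G$.

Let $\mathrm{Stab}$ be the space of locally finite stability conditions $\sigma=(Z,\mathcal P)$ on $\mathcal D$ with $Z\in\mathcal Z$. We use the basic facts from [B1]:

- the extreme phases $\phi^\pm_\sigma(A)$ and the mass of $A$ are continuous in $\sigma$;
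- semistability is a closed condition;
- $\sigma$ is determined by $Z$ and its heart $\mathcal A_\sigma=\mathcal P(0,1]$.

Write $\mathcal D^{\le0}_\sigma=\mathcal P(>0)$, and $H^j_\sigma$ for cohomology with respect to $\mathcal A_\sigma$. For $A,B$ in one heart,
$$(A,B)=\hom(A,B)-\operatorname{ext}^1(A,B)+\hom(B,A).\tag{1}$$

**Lemma 2.1.** *The class of a stable object is radical or a multiple of a root in $\tilde R$. The map $\mathrm{Stab}\to\mathcal Z$ is a covering.*

*Proof.* A stable object has a field of endomorphisms. Over $\bar k$ it therefore splits into Galois-conjugate summands with scalar endomorphisms and no negative self-extensions. Each summand has square at most 2 in the even simply laced lattice, so its class is a root or radical. Summing over the orbit proves the first claim.

For $\beta$ a root or radical, we have $|Z(\beta)|\ge\epsilon\|\beta\|$, with $\epsilon>0$ uniform on compact subsets of $\mathcal Z$. This holds because $R$ is finite and $Z$ is injective on the real radical. Bridgeland's deformation theorem [B1, Theorem 7.1] thus applies with a radius depending only on $Z$. The covering property follows as in [B2, §8]. ∎

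## 3. Hearts and wall-crossing

Write $Z=-x+iy$. The real forms $x,y$ range over the affine spaces
$$X=\{x(\delta_1)=1,\ x(\delta_2)=0\},\qquad Y=\{y(\delta_1)=0,\ y(\delta_2)=1\}.$$
The hyperplanes $y(\alpha)=0$ triangulate $Y$ into alcoves. One alcove is $F_0=\{y(\alpha_i)>0,\ 0\le i\le n\}$.

For an open face $F$, let $F^*$ be its open star, which is convex. Let $R_F$ be the set of roots vanishing on $F$. The hyperplanes $x(\alpha)=0$, for $\alpha\in R_F$, form an affine reflection arrangement in $X$, possibly reducible or empty. We call its chambers *$F$-chambers*.

An *$F$-tile* is a connected component of $\{\sigma:y\in F\}$. It maps homeomorphically onto $a\times F$ for an $F$-chamber $a$. Its *wall roots* are the roots that define the walls of $a$ and are positive on $a$. The wall roots in each irreducible component have a positive linear combination equal to $\delta_1$.

Call an object of $\mathcal A_\sigma$ *light* if $y$ vanishes on it. The light objects form the finite length Serre subcategory $\mathcal P(1)$.

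**Lemma 3.1.** *The heart and its light objects are constant on each tile.*

*Proof.* Fix an object $A\neq0$ and a compact path $\sigma_t$ in the tile. The mass of $A$ is bounded, so its stable factors have finitely many possible classes. For each such class, $y_t$ vanishes either always or never.

Suppose $\phi^-_{t_0}(A)=m\in\mathbb Z$. For nearby $t$, the number $\phi_t^-(A)$ is the phase of one of these classes on which $y_{t_0}$ vanishes, so it equals $m$. Thus $\{t:\phi^-_t(A)=m\}$ is open and closed. The same holds for $\phi^+$, and the lemma follows. ∎

We write $\mathcal A_g$ and $\mathcal D_g^{\le0}$ for a tile $g$. Slope stability of sheaves gives an $F_0$-tile $U$ with heart $\mathrm{Coh}$. Every $\mathcal O_{C_i}(m)$ is stable on $U$. Let $\mathrm{Stab}^\circ$ be the component of $\mathrm{Stab}$ containing $U$.

**Lemma 3.2 (the Ion–Sahi symmetry).** *There are an autoequivalence $\Theta$ of $\mathcal D$, a homeomorphism $\Psi$ of $\mathrm{Stab}^\circ$, and an increasing bijection $\gamma$ of $\mathbb R$ commuting with $t\mapsto t+1$, such that*
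$$\phi^-_{\Psi\sigma}(\Theta^{-1}A)=\gamma(\phi^-_\sigma(A)),\qquad \gamma(\tfrac14)=0,\quad\gamma(\tfrac12)=\tfrac12,\quad\gamma(1)=\tfrac34 .$$

*Proof.* Put $\Theta(A)=\operatorname{Cone}(\pi^*R\pi_*A\to A)$. Up to shift, its kernel is the ideal of the relative diagonal. For a Gorenstein genus one fibration whose fibres have trivial dualizing sheaf, this kernel gives an equivalence [HLS, Proposition 2.16]. Being an equivalence can be checked over $\bar k$.

On $\Lambda$, the functor $\Theta$ fixes $R$ and $\delta_2$, and sends $\delta_1$ to $\delta_1-\delta_2$. So $\Theta^{-1}$ takes the first affine node to the second and fixes the third, as $\mathfrak a$ does in [IS].

Let $\rho(a+ib)=a+i(b-a)$, and let $\gamma$ be the induced map on phases that fixes $\frac12$. Define $\Psi(Z,\mathcal P)=(\rho Z\Theta,\mathcal P')$, where $\mathcal P'(\gamma(t))=\Theta^{-1}\mathcal P(t)$. This is a homeomorphism of $\mathrm{Stab}$. It remains to show that it preserves $\mathrm{Stab}^\circ$. We show that it fixes any $\sigma\in U$ with $x=\chi$. It visibly fixes the central charge.

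Over $\bar k$ we have $\Theta(\mathcal O_p)=I_p[1]$, where $I_p\subset\mathcal O_C$ is the ideal of $p$. A nonzero subsheaf $J\subset I_p$ has $H^0(J)=0$ and $H^1(J)^*=\operatorname{Hom}(J,\mathcal O_C)\ne0$. So $-\chi(J)\ge1\ge y(J)$, with equality throughout only for $J=I_p$. Hence $I_p$ is stable of phase $\frac14$. For a closed point $p$ over $k$, Galois descent shows that $\Theta(\mathcal O_p)$ is stable. Thus every $\mathcal O_p$ is $\Psi\sigma$-stable of phase 1.

We now argue as in [B2, Lemma 10.1]. Any other $\Psi\sigma$-stable object $A$ of phase in $(0,1]$ has $\operatorname{Hom}(A,\mathcal O_p[j])=0$ for $j\ne0,1$. Locally, $A$ is then a complex of free modules in degrees $-1,0$. Being supported on $C$, it is a sheaf. So the heart of $\Psi\sigma$ is $\mathrm{Coh}$, and $\Psi\sigma=\sigma$. ∎

For an $F$-tile $g$ over $a\times F$, let $O_g$ be the lift of $a\times F^*$ containing $g$.

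**Lemma 3.3.** *Let $\sigma'\in O_g$ have coordinate $y'$ and heart $\mathcal A'$. Let $\mathcal T$ be the class of light objects of $\mathcal A_g$ all of whose nonzero quotients have $y'<0$. Then $(\mathcal T,\mathcal A_g\cap\mathcal A')$ is a torsion pair in $\mathcal A_g$, and $(\mathcal A_g\cap\mathcal A',\mathcal T[-1])$ is a torsion pair in $\mathcal A'$. In particular, $\mathcal D^{\le0}_{\sigma'}$ is the extension closure of $\mathcal D^{\le0}_g$ and $\mathcal T[-1]$.*

*Proof.* Slide $y'$ linearly to a point of $F$, so that $\sigma'$ tends to some $\sigma=(Z,\mathcal P)\in g$. By Lemma 3.1, $\mathcal A'$ does not change before the endpoint. By continuity, $\mathcal P(0,1)\subset\mathcal A'$.

Also by continuity, each light $A$ fits in a triangle $A^+\to A\to A^-$ with $A^+\in\mathcal A'[1]$ and $A^-\in\mathcal A'$. The phases of $A^\pm$ tend to 1, so both are light. If $A^+\ne0$ then $y'(A^+)<0$, while $y'(A^-)\ge0$.

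Hence $\mathcal A_g$ and $\mathcal A'$ differ by a tilt. The torsion class $\mathcal A_g\cap\mathcal A'[1]$ is closed under quotients, so these inequalities identify it with $\mathcal T$. ∎

Let $\alpha$ be a wall root of an $F$-tile $g$. Starting in $g$, move $y$ into $F^*\cap\{y(\alpha)>0\}$, move $x$ across the wall $\alpha$, and move $y$ back to $F$. We arrive in an $F$-tile $g^\alpha$. We draw an *arrow* $g\to g^\alpha$.

**Lemma 3.4.** *Suppose a curve object $S$ of class $\alpha$ is light in $\mathcal A_g$. Then $S$ is simple, $g^\alpha=\mathrm{tw}_S^{-1}g$, and*
$$\mathcal D^{\le0}_{g^\alpha}=\{A\in\mathcal D_g^{\le0}:\operatorname{Hom}(A,S)=0\}.\tag{2}$$

*Proof.* By Lemma 2.1, a generic point of the wall is nonnegative on the classes of light simple objects, and vanishes only on multiples of $\alpha$. Since $\alpha$ is primitive, $S$ is simple.

Let $\mathcal B$ be the tilt of $\mathcal A_g$ generated by $S[1]$ and ${}^\perp S=\{A\in\mathcal A_g:\operatorname{Hom}(A,S)=0\}$. For $A\in{}^\perp S$, the complex $R\operatorname{Hom}(S,A)$ lies in degrees $0,1$, and evaluation is injective in degree 0. Hence $\mathrm{tw}_SA\in\mathcal A_g$. Also $\mathrm{tw}_S(S[1])=S$. Therefore the $F$-tile $h=\mathrm{tw}_S^{-1}g$ has heart $\mathcal B$, and its aisle is the right side of (2). It lies over the same chamber as $g^\alpha$.

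Choose $y'$ in an alcove of $F^*$ with $y'(\alpha)>0$. Applying Lemma 3.3 to $g$ and to $h$ gives classes $\mathcal T_g,\mathcal T_h$ and aisles $\mathcal D'_g,\mathcal D'_h$.

We have $S[1]\in\mathcal T_h$. We also have $\mathcal T_g\subset\mathcal T_h$. Indeed, $T\in\mathcal T_g$ lies in ${}^\perp S$, and a quotient of $T$ in $\mathcal B$ is an extension of an $\mathcal A_g$-quotient of $T$ by copies of $S[1]$. It follows that
$$\mathcal D'_g\subset\mathcal D'_h\subset\mathcal D'_g[-1].$$
So the two hearts differ by a tilt. Moving $x$ gives them the same central charge, which forces the tilt to be trivial. Thus $O_g$ and $O_h$ meet the same tile over $y'$, and $h=g^\alpha$. ∎

**Lemma 3.5.**

1. *Every tile of $\mathrm{Stab}^\circ$ over an alcove is a $G$-translate of $U$.*
2. *Every wall root $\alpha$ of a tile $g\subset\mathrm{Stab}^\circ$ is the class of a light simple curve object $S_\alpha$. We call these the wall objects of $g$.*
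3. *Every other light simple object has radical class and has no extensions with the wall objects.*

*Proof.* (1) Let $g\subset\bar U$ be a tile over a wall of $F_0$. One of its wall roots is the class $\alpha$ of some $S=\mathcal O_{C_i}(m)$. This object is light, since it is stable on $U$. As $y(\alpha)>0$ on $U$, we have $g^\alpha\subset\bar U$. By Lemma 3.4, the tile on the other side of $g$ is $\mathrm{tw}_SU$. Faces of codimension at least two do not disconnect $\mathrm{Stab}^\circ$, so (1) follows.

(2) Choose an alcove in $F^*$ having $y(\alpha)=0$ as a wall. By (1), we may assume it is $F_0$ and that $g\subset\bar U$. Then $\alpha=\pm[\mathcal O_{C_i}(m)]$ for some $i,m$. This sheaf is semistable on $g$, so a shift of it is light of class $\alpha$. It is simple by Lemma 3.4.

(3) For any other light simple $P$, formula (1) gives $(P,S_\alpha)=-\operatorname{ext}^1(P,S_\alpha)\le0$ for all wall roots $\alpha$. The positive relations among the wall roots force equality. The class of $P$ lies in the span of $R_F$ and $\delta_1$, so it is radical. ∎

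From now on we work in $\mathrm{Stab}^\circ$.

### The Salvetti complex over a face

We will use McCord's theorem [Mc, Theorem 6]. Suppose a space has an open cover in which the intersection of any two members is a union of members. Then a map to that space is a weak equivalence if it is one over each member.

Fix $F$. Stratify $\mathcal Z\cap\{y\in F^*\}$ by the sets $b\times c$. Here $b\subset X$ is an open face of the arrangement $R_F$, and $c$ is a chamber cut out of $F^*$ by the roots of $R_F$ vanishing on $b$. Lift these strata to $\mathrm{Stab}^\circ$.

The lifted strata index the cells of a covering of the Salvetti complex [Sal]. Its vertices are the $F$-tiles, and its edges are the arrows. It has one polytope $e(g,L)$ for each tile $g$ and each set $L$ of wall roots of $g$ generating a finite reflection group $W_L$. On the corresponding stratum, $x(\alpha)=0$ and $y(\alpha)>0$ for $\alpha\in L$.

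A *path* will always follow the arrows. It is *reduced* if it crosses no hyperplane twice. The vertices of $e(g,L)$ are the ends of the reduced paths from $g$ within the $W_L$-orbit of its chamber. We call $g$ the *top* of this polytope. By Matsumoto's theorem, two reduced paths from $g$ to the same chamber end at the same tile.

The open star of a stratum is contractible: move $y$ linearly into $c$, and then $x$ into $b$. So by McCord's theorem, an open union of strata is weakly equivalent to the corresponding subcomplex, compatibly with inclusions.

**Lemma 3.6.** *Consider a reduced path from $g$ to $h$.*

1. *We have $\mathcal D_g^{\le-1}\subset\mathcal D_h^{\le0}\subset\mathcal D_g^{\le0}$. A wall object of $h$ lies in $\mathcal A_g[1]$ if its wall separates the two chambers, and in $\mathcal A_g$ otherwise. In particular, the wall objects crossed by the path lie in $\mathcal A_g$.*
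2. *Let $L$ be any set of wall roots of $g$. If the path stays in the $W_L$-orbit of its first chamber, the wall objects crossed are iterated extensions of the $S_\alpha$, $\alpha\in L$.*

*Proof.* (1) Given the inclusions, the hearts differ by a tilt. So a simple object of $\mathcal A_h$ lies in $\mathcal A_g$ or $\mathcal A_g[1]$, and the sign of its class on the first chamber decides which. By (2), crossing a wall object that lies in $\mathcal A_g$ preserves the inclusions. Now induct on the length.

(2) The wall objects of $g^\alpha$ are the objects $\mathrm{tw}_{S_\alpha}^{-1}S_\beta$. By induction, the objects crossed lie in the triangulated category generated by the $S_\alpha$, $\alpha\in L$. They also lie in $\mathcal A_g$, where the $S_\alpha$ are simple. ∎

## 4. The height function and its local structure

Fix an object $E$ that generates $\mathcal D$ as a thick subcategory. Put
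$$K=\{\sigma\in\mathrm{Stab}^\circ:\phi^-_\sigma(E)>0\},\qquad f(\sigma)=y(H^0_\sigma E)\quad(\sigma\in K).$$
The set $K$ is open and is a union of tiles.

Let $g\subset K$ be an $F$-tile and $M=H^0_gE$. By Lemma 3.3, $O_g\subset K$. At a point of $O_g$, the object $H^0E$ is $M/M^+$, where $M^+$ is the largest subobject of $M$ in $\mathcal T$. For any $T\subset M$ we have $y(T)\ge y(T\cap M^+)\ge y(M^+)$ at that point. So on $O_g$ the function $f$ equals
$$f_g(y)=\max_{T\subset M}y(M/T)=\max_{T\subset M\text{ light}}y(M/T).\tag{3}$$
The last maximum involves finitely many classes. Hence $f_g$ is continuous and convex on $F^*$.

For a vertex $v$ of $Y$, put $f_v(\sigma)=v(H^0_\sigma E)$ on $K\cap\{y\in v^*\}$. This is locally constant, because $v(M^+)=0$. It is nonnegative, and all the values of all the $f_v$ lie in a single set $\frac1q\mathbb Z$. If $y=\sum t_vv$ in barycentric coordinates, then $f=\sum t_vf_v$.

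Let $D(g)$ be the set of wall roots $\alpha$ with $\operatorname{Hom}(E,S_\alpha)=0$. Formula (2) and Lemma 3.6 give three facts.

- If the end of an arrow lies in $K$, so does its start.
- For $g\subset K$, we have $g^\alpha\subset K$ exactly when $\alpha\in D(g)$.
- For $g\subset K$, all reduced paths from $g$ within the $W_{D(g)}$-orbit stay in $K$.

**Lemma 4.1.** *Let $g\subset K$, $\alpha\in D(g)$, and $y\in F^*$ with $y(\alpha)\ge0$. Then $f_{g^\alpha}(y)=f_g(y)\le f_g(s_\alpha y)$.*

*Proof.* For $y(\alpha)>0$, the points of $O_g$ and $O_{g^\alpha}$ over $y$ lie in one tile. This gives the equality, which extends to $y(\alpha)=0$ by continuity.

Put $S=S_\alpha$, and let $Q$ be a quotient of $M$ with $y(Q)=f_g(y)$. Let $S^{\oplus m}$ be the $S$-isotypic part of the socle of $Q$. Since $\operatorname{Hom}(Q,S)=0$, formula (1) gives $(Q,\alpha^\vee)\le m$. Therefore
$$(s_\alpha y)(Q/S^{\oplus m})=y(Q)+\bigl(m-(Q,\alpha^\vee)\bigr)y(\alpha)\ge y(Q).\qquad∎$$

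A *horizontal leaf* is a component of a set $\{y=\text{const}\}$. For fixed $F$, a *vertical leaf* is a component of a set $\{x=\text{const},\ y\in F^*\}$. Each leaf maps homeomorphically onto a convex set.

**Lemma 4.2.** *Let $V\subset V'$ be open sets, and fix one kind of leaf. Suppose every leaf meeting $V'$ meets both $V$ and $V'$ in nonempty convex sets. Then $V\to V'$ is a homotopy equivalence.*

*Proof.* For $\sigma\in V'$, choose a point of $V$ on its leaf. The same leaf coordinate works for all points near $\sigma$. A partition of unity gives a continuous leaf-preserving map $V'\to V$. The straight-line homotopy from it to the identity preserves both sets. ∎

**Lemma 4.3.** *Let $\ell$ be a horizontal leaf over $y'\in F^*$, and let $A$ be any object of $\mathcal D^{\le0}_\ell$. Each $x\in\ell$ lying in an $F$-chamber belongs to $O_g$ for a unique $F$-tile $g=g(x)$. There is a convex set $P\subset\ell$ such that, for these $x$,*
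$$A\in\mathcal D^{\le0}_{g(x)}\iff x\in P .$$
*Moreover, $P$ contains such an $x$.*

*Proof.* Fix $y_F\in F$. Define $P$ by the inequalities $x(Q)>0$, for all nonzero quotients $Q$ of $H^0_\ell A$ with $y_F(Q)=0$. We apply Lemma 3.3.

If $A\in\mathcal D_g^{\le0}$, then $H^0_\ell A$ and all its quotients lie in $\mathcal A_g\cap\mathcal A_\ell$, so $x\in P$. Otherwise $H_\ell^0A$ has a nonzero quotient in $\mathcal T[-1]$. This quotient has $y_F=0$ and $x<0$, so $x\notin P$.

For the last claim, fix $x\in\ell$ in an $F$-chamber. Quotients with $y'(Q)=0$ have $x(Q)>0$. For the others, $x(Q)/y'(Q)$ is bounded below, by the Harder–Narasimhan property. So $x+t(y'-y_F)$, which stays in $\ell$, lies in $P$ for $t\gg0$. It lies in an $F$-chamber for all but countably many $t$. ∎

A *block* over $F$ is a component $N$ of $K\cap\{y\in F^*\}$. It is *flat of level $c$* if $f_v=c$ on $N$ for every vertex $v$ of $F$.

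For the rest of this section, $N$ is flat of level $c>0$. Call an $F$-tile $g\subset N$ *high* if $f_g\ge c$ on $F^*$, and *low* otherwise. By Lemma 4.1, an arrow in $K$ starting at a low tile ends at a low tile. Call $g$ a *sink* if $D(g)=\emptyset$.

**Lemma 4.4.** *Let $g$ be high. Only finitely many tiles are ends of reduced paths in $K$ starting at $g$. In particular, $W_{D(g)}$ is finite.*

*Proof.* Put $M=H^0_gE$. Let $\eta$ be a linear form that vanishes on the radical but not on all of $R_F$. We claim that $M$ has a light quotient $Q$ with $\eta(Q)>0$.

Take $y'=y_F+\epsilon\eta\in F^*$, with $y_F\in F$ and $\epsilon>0$. By Lemma 3.5(1), after applying an element of $G$ we may assume that $y'\in\bar F_0$ and $g\subset\bar U$. Some $i$ has $y_F(\alpha_i)=0$ and $\eta(\alpha_i)>0$.

Since $g$ is high, $y(H^0_UE)\ge c$ on $\bar F_0$. Evaluating at the vertex opposite the wall $\alpha_i$ shows that the sheaf $H^0_UE$ contains $C_i$ in its support. So for $m\gg0$ there is a nonzero map $E\to L=\mathcal O_{C_i}(m)$, and $L$ is light in $\mathcal A_g$.

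Let $Q$ be the image of $M\to L$ in $\mathcal A_g$. At a point of $O_g$ over $y'$, the object $L$ is semistable of phase in $(0,1)$. By Lemma 3.3, its subobject $Q$ lies in the heart there. It maps nontrivially to $L$, so it does not have phase 1. Thus $y'(Q)>0$, which proves the claim.

By compactness, finitely many light quotients $Q_j$ suffice for all $\eta$. The region $\{x:x(Q_j)>0\text{ for all }j\}$ is then bounded modulo the directions annihilating $R_F$. So it contains finitely many $F$-chambers.

A wall object $S$ crossed by a reduced path in $K$ from $g$ lies in $\mathcal A_g$ and has $\operatorname{Hom}(M,S)=0$. Hence $\operatorname{Hom}(Q_j,S)=0$. By (2), the $Q_j$ remain light objects of the heart along the path. So the path stays in the region above. ∎

**Lemma 4.5.** *Only finitely many high tiles can be reached by paths from a given high tile $g$.*

*Proof.* Let a path lead from $g$ to a high tile $h$. Every tile on such a path is high. Consider all paths of that length from $g$ to $h$, and all ways of cutting them into nonempty reduced pieces. Choose one for which the sequence of lengths of the pieces is lexicographically largest. Let $g=g_0,g_1,\dots,g_r=h$ be the ends of the pieces. By Lemma 4.4, it suffices to bound $r$ independently of $h$.

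Put $\mathcal A_j=\mathcal A_{g_j}$ and $\mathcal F_j=\mathcal A_{j-1}\cap\mathcal A_j[-1]$. By Lemma 3.6, $\mathcal F_j$ is a nonzero torsion-free class in $\mathcal A_{j-1}$. Its objects are light.

Let $S$ be a simple object of $\mathcal A_j$ lying in $\mathcal F_{j+1}$, with $j\ge1$. Its class changes sign between the chambers of $g_j$ and $g_{j+1}$. So it is a wall object, and piece $j+1$ can be chosen to start by crossing it. By maximality, this arrow cannot be appended to piece $j$ as a reduced path. Lemma 3.6 now gives $S[-1]\in\mathcal F_j$.

Working backwards from $j=r$, we find simple objects $S_j\in\mathcal F_j$ and monomorphisms $S_j\hookrightarrow S_{j+1}[-1]$ in $\mathcal A_{j-1}$. We have $S_1[j-1]\in\mathcal D^{\le0}_{g_{j-1}}$, so $\operatorname{Hom}(S_1[j-1],-)$ is left exact on $\mathcal A_{j-1}$. Induction gives $\operatorname{Hom}(S_1[r-1],S_r)\ne0$. Since $S_r\in\mathcal A_h[-1]$,
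$$S_1[r-1]\notin\mathcal D_h^{\le0}.$$

On the other hand, $E$ generates $\mathcal D$, and $g$ has finitely many wall objects. So there is $m_0$ such that every aisle containing $E$ contains $S[m]$, for every wall object $S$ of $g$ and every $m\ge m_0$. Hence $r\le m_0$. ∎

**Proposition 4.6.** *A flat block $N$ of level $c>0$ is of exactly one of two types.*

- ***Descending:*** *$N$ has no high sink, and $N\cap\{f<c\}\to N$ is a weak equivalence.*
- ***Minimal:*** *$f\ge c$ on $N$, and $N$ is weakly contractible. It has a unique sink, which is reached by a path from each of its $F$-tiles.*

*Proof.* Let $N^\flat\subset N$ be the open union of the strata all of whose vertices lie in $K$. Let $\mathcal C$ be the corresponding subcomplex.

By Lemma 4.3, $N^\flat$ meets each horizontal leaf of $N$ in a nonempty convex set, namely the interior of $\bar P$. Also $f$ is constant on horizontal leaves. By Lemma 4.2, the inclusions
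$$N^\flat\to N,\qquad N^\flat\cap\{f<c\}\to N\cap\{f<c\}$$
are homotopy equivalences. In particular, $\mathcal C$ is connected.

Let $N_0\subset N^\flat$ be the union of the strata with low top. It is open, and corresponds to the full subcomplex $\mathcal C_0$ on the low tiles.

On the stratum of $e(g,L)$ we have $f=f_g(y)$ and $L\subset D(g)$. Suppose $g$ is low, and take $y$ with $f_g(y)<c$. By Lemma 4.1, we can reflect $y$ into the closed dominant chamber of $W_L$ without increasing $f_g$. We can then perturb it into the open chamber. So $\{f<c\}$ meets each vertical leaf of $N_0$ in a nonempty convex set. By Lemma 4.2, $N^\flat\cap\{f<c\}\to N_0$ is a homotopy equivalence.

It remains to compare $\mathcal C_0$ with $\mathcal C$. Arrows strictly decrease the aisle, so paths do not repeat tiles. By Lemma 4.5, each high tile has finite *depth*, defined as the greatest length of a path of high tiles starting there. Add the high tiles to $\mathcal C_0$ in order of depth, taking full subcomplexes.

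When $g$ is added, every new cell containing it has top $g$. Since $W_{D(g)}$ is finite, these cells are exactly the faces containing $g$ of the single polytope $e(g,D(g))$. If $D(g)\neq\emptyset$, this polytope deformation retracts onto the union of its other faces. If $D(g)=\emptyset$, we have added an isolated point.

Thus $\mathcal C_0\sqcup\{\text{high sinks}\}\to\mathcal C$ is a homotopy equivalence. As $\mathcal C$ is connected, either there is no high sink, or $\mathcal C_0$ is empty and there is exactly one. These are the two cases. ∎

The next lemma shows that the type is constant along a plateau of $f$.

**Lemma 4.7.** *Let $N\subset N'$ be flat blocks of level $c>0$, over $F$ and over a face $F'$ of $F$ respectively. Then they have the same type.*

*Proof.* If $N'$ is minimal, so is $N$. Conversely, suppose $N$ is minimal. Let $g$ be its sink and $M=H^0_gE$. We will find a high sink in $N'$.

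*Step 1: auxiliary objects.* By (3) and the inequality $f_g\ge c$, the convex hull of the classes $[M/T]$, with $T$ light, contains a radical vector $z$. It satisfies $y(z)=c$ for all $y\in Y$.

Choose a linear form $\lambda$ whose maximum on this polytope is attained exactly on the face having $z$ in its relative interior. The light subobjects $T$ minimizing $\lambda(T)$ are closed under sums and intersections. Let $T_-$ and $T_+$ be the smallest and largest of them.

Choose finitely many maximal chains of minimizers that together realize all vertices of the face. Let $\mathcal Q$ be the family of quotients $M/T$ along these chains, and $\mathcal J$ the family of successive factors of the chains. Then
$$z=\sum_{Q\in\mathcal Q}t_Q[Q],\qquad t_Q>0,\quad\sum t_Q=1.\tag{4}$$

Put $Q_\infty=M/T_+$. Let $B$ be the fibre of $E\to M/T_-$, so that $B\in\mathcal D_g^{\le0}$ and $H_g^0B=T_-$. By the choice of the chains:

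- nonzero quotients of $T_-$ have $\lambda<0$;
- nonzero light subobjects of $Q_\infty$ have $\lambda>0$;
- each $J\in\mathcal J$ has $\lambda=0$, and its proper nonzero subobjects have $\lambda>0$.

Taking images of morphisms, we obtain for $J,J'\in\mathcal J$:
$$\operatorname{Hom}(B,J)=\operatorname{Hom}(B,Q_\infty)=\operatorname{Hom}(J,Q_\infty)=0,\quad\text{and nonzero maps }J\to J'\text{ are isomorphisms.}\tag{5}$$

In particular, each $J$ is indecomposable. If its class is not radical, Lemma 3.5(3) shows that it contains a wall object of $g$. Since $g$ is a sink,
$$\operatorname{Hom}(E,J)\ne0\quad\text{whenever }[J]\text{ is not radical.}\tag{6}$$
Statements (4)–(6) do not refer to a heart.

*Step 2: good tiles.* Call an $F'$-tile $h$ *good* if $B\in\mathcal D^{\le0}_h$ and all the $J$ and $Q_\infty$ lie in $\mathcal A_h$. For a good tile, $h\subset K$ and every $Q\in\mathcal Q$ is a quotient of $H^0_hE$. By (3) and (4), $f_h\ge c$.

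Apply Lemma 4.3 to $B\oplus Q_\infty\oplus\bigoplus J$, the face $F'$, and a leaf of $g$. It gives a tile $h$ whose aisle contains these objects. By Lemma 3.3, $\mathcal A_g\subset\mathcal D_h^{\ge0}$. So $h$ is good, and $h\subset N'$.

*Step 3: arrows in $K$ preserve goodness.* Let $S$ be a wall object of a good tile with $\operatorname{Hom}(E,S)=0$. Then $\operatorname{Hom}(Q,S)=0$ for all $Q\in\mathcal Q$. By (2), we must show that $B$ and the $J$ have no nonzero maps to $S$.

Suppose first that $S$ embeds in no $Q\in\mathcal Q$. By (1) and (4),
$$0=(z,S)=-\sum t_Q\operatorname{ext}^1(Q,S),$$
so all these Ext groups vanish. Each $J$ is the fibre of a map between members of $\mathcal Q$, and $B$ is the fibre of a map from $E$ to a member. The long exact sequences give the required vanishing.

Otherwise $S$ embeds in $Q_\infty$ or in some $J'$. Composing with this embedding, a nonzero map from $B$ or $J$ to $S$ contradicts (5) unless $S\cong J'$. That is excluded by (6).

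So every path in $K$ from $h$ consists of high tiles. By Lemma 4.5, one of them ends in a high sink. Hence $N'$ is minimal. ∎

## 5. Global contraction

Let $K_{\le c}$ be the union of the blocks over vertices $v$ on which $f_v\le c$. Define $K_{<c}$ similarly. These sets are open.

**Proposition 5.1.** *For every $c\ge0$, the inclusion $K_{\le c}\to K$ is a weak equivalence onto a union of components.*

*Proof.* The levels are discrete. So it suffices to prove the same statement for $K_{<c}\to K_{\le c}$ when $c>0$.

Keep $x$ fixed, multiply each barycentric coordinate $t_v$ of $y$ by $e^{-sf_v}$, and renormalize. This defines a continuous flow on $K$. It preserves tiles and does not increase $f$. It carries every compact subset of $K_{<c}$ into $\{f<c\}$ in finite time. So for every block $N$, the inclusion $N\cap\{f<c\}\to N\cap K_{<c}$ is a weak equivalence.

The set $K_{\le c}$ is the union of $K_{<c}$ and the flat blocks of level $c$. If two such blocks contain $\sigma$, their faces span a face. The block over that face containing $\sigma$ is flat of level $c$ and lies in both. By Lemma 4.7, all three have the same type. Also, minimal blocks miss $K_{<c}$. Hence the minimal blocks form a union of components of $K_{\le c}$.

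The remaining components are covered by the descending blocks and the open subsets of $K_{<c}$. Proposition 4.6 and McCord's theorem show that $K_{<c}$ is weakly equivalent to their union. ∎

**Proposition 5.2.** *Suppose $\phi^-_{\sigma_0}(E)>1$. Then*
$$\pi_j\bigl(\{\phi^-(E)>\tfrac34\},\sigma_0\bigr)\to\pi_j(K,\sigma_0)$$
*is surjective for all $j\ge1$.*

*Proof.* We have $\sigma_0\in K_{\le0}$. By Proposition 5.1, it suffices to show that $K_{\le0}\cap\{\phi^-(E)>\frac34\}\to K_{\le0}$ is a homotopy equivalence.

The set $K_{\le0}$ is a union of horizontal leaves. On such a leaf, $\phi^-(E)>\frac34$ means that $x(Q)>y(Q)$ for all nonzero quotients $Q$ of $H^0E$. This is a convex condition.

Some vertex $v$ of the face of $y$ has $v(H^0E)=0$. As $v\ge0$ on the heart, $v$ vanishes on every such $Q$. As in Lemma 4.3, the point $x+t(y-v)$ stays on the leaf and satisfies the condition for $t\gg0$. Now apply Lemma 4.2. ∎

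**Theorem 5.3.** *The space $\mathrm{Stab}^\circ$ is contractible.*

*Proof.* Take a vertex $v$ of $F_0$, a tile $g_0\subset\bar U$ over $v$, and a point $\sigma_0\in g_0$. Put
$$A=\bigoplus_i\bigl(\mathcal O_{C_i}(m)\oplus\mathcal O_{C_i}(m+1)\bigr)^{\oplus n_i},\qquad E=A\oplus\bigoplus_\alpha S_\alpha,$$
where $\alpha$ runs over the wall roots of $g_0$.

The object $E$ generates $\mathcal D$, since sheaves supported on $C$ are filtered by sheaves on the lines $C_i$. For $m\gg0$, all $\sigma_0$-phases of $E$ lie in $(\frac12,1]$. For $t\le0$, put $K^t=\{\phi^-(E)>t\}$. All homotopy groups below are based at $\sigma_0$.

*Step 1: $\pi_j(K^0)=0$ for $j\ge1$.* The class of $A$ is radical, and $y(A)=2$. By (3),
$$f_{g_0}(y)\ge2+\sum_\alpha\max(y(\alpha),0).$$
The wall roots span $\Lambda$ rationally modulo the radical, and satisfy positive relations there. So the right side exceeds 2 for $y\ne v$.

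Thus $g_0$ is a high sink, and its block $N$ is minimal of level 2. Every $v$-tile $g\subset N$ has a path to $g_0$. Lemma 4.1 then gives $f_g(y)>2$ for all $y\in v^*\setminus\{v\}$.

Suppose $N$ met a block over another vertex $w$ with $f_w\le2$. By Lemma 4.3, some $f_g$ would be at most 2 at the midpoint of $[v,w]$, which is impossible. So $N$ is a component of $K_{\le2}$. It is weakly contractible, and Proposition 5.1 gives the claim.

*Step 2: alternating the two affine structures.* Let $p\le-1$ be an integer. Proposition 5.2, applied to $E[-p]$, shows that $\pi_j(K^{p+3/4})\to\pi_j(K^p)$ is onto. Hence so is
$$\pi_j(K^{p+1/4})\to\pi_j(K^p).$$

Next apply Proposition 5.2 to the generator $\Theta^{-1}E[-p]$ at the point $\Psi\sigma_0$, where its phases exceed $\frac32$. Transporting back by Lemma 3.2, we find that
$$\pi_j(K^{p+1})\to\pi_j(K^{p+1/4})$$
is onto.

By Step 1 and induction, $\pi_j(K^p)=0$ for all integers $p\le0$ and all $j\ge1$. Every compact subset of the connected manifold $\mathrm{Stab}^\circ$ lies in some $K^p$. So $\mathrm{Stab}^\circ$ is contractible. ∎

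By Lemma 2.1, $\mathrm{Stab}^\circ$ covers $\mathcal Z$. This proves Theorem A.

**Proof of Corollary B.** (1) The double affine Weyl group acts freely and properly discontinuously on the regular part of its tube domain. The quotient has the double affine Artin group as its fundamental group [vdL, Io]. The regular part is homeomorphic to $\mathcal Z\times\mathbb H\times\mathbb C$, where the upper half-plane $\mathbb H$ records the modulus of the elliptic curve. So the quotient is an aspherical manifold, and the group is torsion-free.

Fixing the modulus gives a homotopy equivalent quasi-projective variety, which has the homotopy type of a finite complex. A finite cover of this variety is a $\mathbb C^*$-bundle over the complement of the root divisors in an abelian variety of dimension $n$. The sum of these divisors is ample, so the complement is affine.

The theorems of Andreotti–Frankel and Serre now bound the cohomological dimension by $n+1$. Equality holds because the group contains $\mathbb Z^{n+1}$, generated by the lattice $\{X_\beta\}$ and the central element $X_\delta$ of [IS].

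(2) By Looijenga [Lo], the discriminant complement of $\tilde E_n$ is homotopy equivalent to the regular orbit space for $R=E_n$, $n=6,7,8$. Apply (1). ∎
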